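\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{On boundaries of isomorphic Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
Dranishnikov conjectured that isomorphic Coxeter groups have homeomorphic boundaries.
We disprove this conjecture.
For every $k$ we construct a one-ended Coxeter group with $k$ Coxeter generating sets, related by diagram twists, whose Davis complexes have pairwise non-homeomorphic visual boundaries.
The boundaries are distinguished by the growth exponent of the centralizer of a parabolic subgroup, which we recover from the topology alone.
The same invariant shows that a right-angled Coxeter group can have continuum many CAT(0) boundaries.
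\end{abstract}

\section{Introduction}

\subsection{Background and summary of the results}

A Coxeter system is a pair $(W,S)$ in which the group $W$ is presented as
\[
W=\langle S \mid (st)^{m_{s,t}}=1 \ \text{ whenever } m_{s,t}<\infty\rangle ,
\]
with $m_{s,s}=1$ and $m_{s,t}=m_{t,s}\in\{2,3,\dots,\infty\}$ for $s\neq t$.
Here $S$ will always be finite.
The group $W$ acts properly and cocompactly on the Davis complex $\Sigma(W,S)$, a piecewise Euclidean complex with edges of length one, which is CAT(0) by a theorem of Moussong (see \cite{Dav}).
The visual boundary $\partial\Sigma(W,S)$ is called the \emph{boundary} of the Coxeter system.
One group may carry several non-isomorphic Coxeter systems.
The \emph{rigidity conjecture} of Alexander Dranishnikov \cite{Dra} (see also \cite{Hos03,Kap}) asserts that the boundary does not notice this: isomorphic Coxeter groups have homeomorphic boundaries.

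The purpose of this paper is to show that the conjecture is false.
Let $(H,R)$ be a Coxeter system in which three of the generators generate free factors of order two.
We form a Coxeter system $(W,S)$ with
\begin{equation}\label{eq:intro}
W=(H\times H)*_{D}G*_{D}(H\times H)*_{D}G*_{D}(H\times H),
\end{equation}
where $G$ is the reflection group of a right-angled hyperbolic hexagon and the letters $D$ stand for four infinite dihedral parabolic subgroups.
The centralizer of each $D$ is a copy of $H$.
Our central result (Theorem \ref{thm:main}) is that \emph{the homeomorphism type of $\partial\Sigma(W,S)$ determines the exponential growth rate of this centralizer in the CAT(0) metric}.
The homeomorphisms are not assumed to be compatible with any group action.

The growth rate depends on the shapes of the cells, that is, on the finite parabolic subgroups, and it can change when $R$ is replaced by another Coxeter generating set of $H$.
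In this way we obtain a group with Coxeter generating sets of ranks $34$ and $40$ whose boundaries are not homeomorphic (Theorem \ref{thm:dihedral}).
The conjecture fails even for generating sets that have the same reflections: for every $k$ there is a one-ended Coxeter group with $k$ twist-equivalent generating sets whose boundaries are pairwise non-homeomorphic (Theorem \ref{thm:twist}).
By changing the length of some edges we also obtain a right-angled Coxeter group of rank $22$ with continuum many CAT(0) boundaries (Theorem \ref{thm:rightangled}).
All these boundaries have dimension one, which is the least possible.

The mechanism is the following.
The two limit points of $D$ cut the boundary into infinitely many parts, which apart from one are indexed by the centralizer of $D$.
Each of the indexed parts contains a topologically recognizable row of marked points.
The number of marked points near a given arc measures how far the indexing element is from the identity.
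Counting the parts then gives a scale on the arc, which is the slope divided by the growth rate.
Two commuting dihedral subgroups give two such scales on one arc.
The two slopes are reciprocal, so the product of the scales depends on the growth rate alone.

\subsection{Related works}

Our examples can be related to the work of Koji Nuida \cite{Nui} on centralizers of parabolic subgroups, which builds on that of Brigitte Brink \cite{Bri} and of Brink and Robert Howlett \cite{BH99}.
There the centralizer is assembled, along a graph with loops, from the finite parabolic subgroups, and it is proposed as a tool for studying Coxeter groups as abstract groups.
A twist can slide the loops along the graph; this leaves the centralizer as it is but changes its shape in the Davis complex.
The number that separates the examples of Theorem \ref{thm:twist} can be read off from the positions of the loops.
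Two elementary cases of Nuida's description are quoted below.

The rigidity conjecture holds for word hyperbolic groups, and for groups with isolated flats by the work of Christopher Hruska and Bruce Kleiner \cite{HK}.
It also holds whenever the group determines its diagram, as in the right-angled case \cite{Hos03,Rad}.
Mladen Bestvina \cite{Bes} showed that the boundaries of a group are always shape equivalent.
Tetsuya Hosaka \cite{Hos15} gave conditions for boundaries of Coxeter groups to be equivariantly homeomorphic, and discussed whether a Coxeter group has only one CAT(0) boundary.
Twists were introduced by Noel Brady, Jonathan McCammond, Bernhard M\"uhlherr and Walter Neumann \cite{BMMN}, and Elia Fioravanti \cite{Fio} has recently proved the twist conjecture, which gives them a central place in the isomorphism problem.
We know of no earlier example of a Coxeter group with two non-homeomorphic CAT(0) boundaries.

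For general CAT(0) groups, non-homeomorphic boundaries were found by Christopher Croke and Kleiner \cite{CK00}, and uncountably many by Julia Wilson \cite{Wil}.
These examples vary an angle inside a flat.
Yulan Qing \cite{Qin} showed that this angle is forced to be right when a right-angled Coxeter group acts on such a space.
A change of lengths was known to prevent an equivariant quasi-isometry from extending to the boundary, by work of Philip Bowers and Kim Ruane \cite{BR} and of Croke and Kleiner \cite{CK02}.
That phenomenon does not by itself rule out other homeomorphisms, and the counting argument of Section \ref{sec:exponent} is what rules them out here.

Three further ideas are borrowed.
Examining how distinguished points accumulate on the arcs of a suspension comes from \cite{CK00}.
Recognizing a splitting over two-ended groups by cut pairs is due to Brian Bowditch \cite{Bow}, and for CAT(0) groups to Panos Papasoglu and Eric Swenson \cite{PS}.
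The use of a rigid pattern of lines as a ruler is analogous to the stretch factors of Christopher Cashen and Alexandre Martin \cite{CM}.
No result of these papers is needed in the proofs.

\subsection{Organization of the paper}

Section \ref{sec:prelim} collects standard facts.
Section \ref{sec:space} constructs the group (\ref{eq:intro}) and describes its Davis complex $X$.
Section \ref{sec:decomp} decomposes $\partial X$ and shows that every homeomorphism respects the decomposition.
Section \ref{sec:exponent} recovers the growth exponent, and Section \ref{sec:examples} gives the examples.

\section{Preliminaries}\label{sec:prelim}

\subsection{CAT(0) spaces and their boundaries}

Let $X$ be a proper CAT(0) space with base point $o$.
The space $\overline X=X\cup\partial X$ carries the cone topology and is compact and metrizable.
Local geodesics in $X$ are geodesics.
We use the following standard facts; see \cite[Chapter II.8]{BH}.
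\begin{description}
\item[(B1)] If $Y\subseteq X$ is closed and convex, then $\partial Y$ is a closed subspace of $\partial X$, and a ray from a point of $Y$ to a point of $\partial Y$ lies in $Y$.
\item[(B2)] Let $x_n\in X$ and $z_n\in\partial X$. Suppose that $d(o,x_n)\to\infty$ and that the ray from $o$ to $z_n$ passes within a bounded distance of $x_n$. Then, for $z\in\partial X$, we have $x_n\to z$ if and only if $z_n\to z$.
\item[(B3)] The boundary of a product is the join of the boundaries. Apart from the two ends of $\mathbb R$, the points of $\partial(X\times\mathbb R)$ are the pairs $(\xi,\sigma)\in\partial X\times\mathbb R$, and a sequence $(u_n,k_n)$ in $X\times\mathbb R$ converges to $(\xi,\sigma)$ if and only if $u_n\to\xi$ and $k_n/d(o,u_n)\to\sigma$.
\end{description}

\begin{lem}\label{lem:sides}
Let $X=X^+\cup X^-$, where $X^\pm$ are closed and $L=X^+\cap X^-$ is nonempty and convex.
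Then $X^+$ and $X^-$ are convex, $\partial X=\partial X^+\cup\partial X^-$ and $\partial X^+\cap\partial X^-=\partial L$.
\end{lem}
\begin{proof}
If a geodesic with ends in $X^+$ left $X^+$, a maximal open subsegment outside $X^+$ would have both ends in $L$, contrary to the convexity of $L$.
The same holds for $X^-$.
A ray from a point of $L$ has arbitrarily distant points in one of the two sets, so it lies in that set.
If its end belongs to both $\partial X^+$ and $\partial X^-$, then it lies in $L$ by (B1).
\end{proof}

\begin{lem}\label{lem:join}
Let $A$ and $B$ be nonempty compact metrizable spaces without isolated points.
Then the complement of a finite subset of the join $A*B$ is connected.
\end{lem}
\begin{proof}
Delete from $A$ and $B$ the coordinates of the points of the finite subset, obtaining dense subsets $A_0$ and $B_0$.
The union of the arcs of the join from $A_0$ to $B_0$ is path connected, is dense, and misses the finite subset.
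\end{proof}

\subsection{Coxeter groups}

\subsubsection{Davis complexes}

For $I\subseteq S$ put $W_I=\langle I\rangle$, and let $I^\perp$ be the set of elements of $S\smallsetminus I$ commuting with all of $I$.
We say that $I$ is of \emph{finite type} if $W_I$ is finite.
A \emph{weight} is a function $\lambda:S\to(0,\infty)$.
The Davis complex $\Sigma=\Sigma(W,S,\lambda)$ has vertex set $W$ and one cell for each coset $wW_I$ with $I$ of finite type.
This cell is the Euclidean Coxeter polytope of $W_I$ in which the edges labelled $s$ have length $\lambda(s)$.
For every weight, $\Sigma$ is a proper CAT(0) space on which $W$ acts properly and cocompactly \cite[Theorem 12.3.3]{Dav}.
The complex $\Sigma(W,S)$ is the case $\lambda=1$.

The Davis complex of a direct product of Coxeter systems is the metric product of their Davis complexes.
For $I\subseteq S$, the Davis complex $\Sigma_I$ of $W_I$ is a convex subcomplex of $\Sigma$.
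(In the cases used below this is also immediate from the gluing theorems of \cite[Chapter II.11]{BH}.)

We write $|w|=d(1,w)$ for the CAT(0) distance; word length is never used.
The \emph{growth exponent} of an infinite subset $A\subseteq W$ is
\[
\delta(A)=\limsup_{\rho\to\infty}\frac1\rho\log\#\{w\in A\mid |w|\le\rho\}.
\]
It is finite, and it is the abscissa of convergence of the series $P_A(s)=\sum_{w\in A}e^{-s|w|}$.

\subsubsection{Twists}

Let $J\subseteq S$ be irreducible of finite type, with longest element $w_0$.
Suppose that $S\smallsetminus(J\cup J^\perp)=A\sqcup B$, where $m_{s,t}=\infty$ for all $s\in A$ and $t\in B$.
Then $(S\smallsetminus B)\cup w_0Bw_0$ is again a Coxeter generating set of $W$ \cite{BMMN}, called a \emph{twist} of $S$.
Generating sets related by a sequence of twists are \emph{twist-equivalent}.
They define the same set of reflections.

\subsubsection{Centralizers}

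Nuida \cite{Nui} computes the centralizer $Z_W(W_I)$ from a graph $\mathcal C$.
Its vertices are the ordered tuples of generators to whose simple roots those of $I$ can be moved by $W$.
At a vertex $J$ there is an edge for each $s\notin J$ whose irreducible component in $J\cup\{s\}$ is of finite type.
The loops are reflections, and once transported to the base vertex they generate the reflection part of the centralizer.
We record two cases of \cite[Sections 4 and 5]{Nui}.
The first goes back to Deodhar \cite{Deo}, and the second refines Brink's theorem \cite{Bri}.

\begin{prop}\label{prop:centralizer}
\begin{enumerate}
\item Let $I=\{a,b\}$ with $m_{a,b}=\infty$. Then $\mathcal C$ has one vertex, with a loop for each element of $I^\perp$, and $Z_W(W_I)=W_{I^\perp}$.
\item Let $I=\{x\}$. Then $\mathcal C$ is the component of $x$ in the graph on $S$ formed by the pairs $s\ne t$ with $m_{s,t}$ odd, together with a loop at $s$ for each $t$ with $m_{s,t}$ even.
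If $\mathcal C$ without its loops is a tree and no three generators form a set of finite type, then $Z_W(x)$ is the direct product of $\langle x\rangle$ with a free product of groups of order two, one for each loop.
\end{enumerate}
\end{prop}

\section{The space $X$}\label{sec:space}

\subsection{The two ingredients}

A generator $s$ is \emph{free} if $m_{s,t}=\infty$ for every generator $t\ne s$.
An edge of the Davis complex labelled by a free generator lies in no $2$-cell and separates the complex.
A weighted Coxeter system $(H,R,\lambda)$ is \emph{admissible} if it comes with three distinct free generators $a,b,c$ such that $\lambda(a)=\lambda(b)=1$.
We write $\Sigma_H$ for its Davis complex and $\delta=\delta(H)$ for its growth exponent.
Since $\Sigma_H$ contains the trivalent tree $\Sigma_{\{a,b,c\}}$, we have $0<\delta<\infty$.

Let $\ell=\Sigma_{\{a,b\}}$.
This is a geodesic line, which we parametrize by arc length so that $\ell(2n)=(ab)^n$.
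Its vertices are the points $\ell(k)$ with $k\in\mathbb Z$, and the element $a$ reverses it.
Let $\ell^+$ be its positive end.

\begin{lem}\label{lem:H}
\begin{enumerate}
\item Distinct translates of $\ell$ have no end in common.
\item Every geodesic segment in $\Sigma_H$ that ends at a vertex extends to infinitely many rays. The space $\partial\Sigma_H$ has no isolated point.
\item For every neighborhood $V$ of $\ell^+$ in $\overline{\Sigma_H}$ we have $\delta(V\cap H)=\delta$.
\end{enumerate}
\end{lem}
\begin{proof}
Another translate $\ell'$ is disjoint from $\ell$.
As every edge of $\ell$ separates, there is a vertex of $\ell$ through which all paths from $\ell'$ to $\ell$ pass.
Hence the distance to $\ell'$ tends to infinity along both halves of $\ell$, which proves claim 1.

A segment ending at a vertex misses the interiors of at least two of the three edges labelled $a,b,c$ at that vertex.
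It can be continued along any infinite word in $a,b,c$ that starts with one of these two letters and has no two equal consecutive letters.
Applying this to segments from $1$ to vertices converging to a given boundary point, we obtain the rest of claim 2 from (B2).

Let $H_0$ be the set of vertices on the same side of the edge $\{1,b\}$ as $1$.
The map $h\mapsto bh$ sends $H\smallsetminus H_0$ into $H_0$ and lowers $|h|$ by one, so $\delta(H_0)=\delta$.
For $h\in H_0$ and $n\geq1$, the geodesic from $1$ to $(ab)^nh$ passes through $(ab)^n$.
Thus $|(ab)^nh|=2n+|h|$, and $(ab)^nH_0\subseteq V$ for large $n$.
This proves claim 3.
\end{proof}

Next let $G$ be the group generated by the reflections in the sides of a regular right-angled hexagon in $\mathbb H^2$.
Name the generators $a,a',e,b,b',e'$ in cyclic order, so that consecutive ones commute and all other products have infinite order.
Its Davis complex $\Sigma_G$, with weight $1$, is a plane tiled by unit squares, six at each vertex.
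The translates of the geodesic lines $\Sigma_{\{a,b\}}$ and $\Sigma_{\{a',b'\}}$ are called the \emph{seams} of $\Sigma_G$.
Two disjoint pairs of points of a circle are \emph{linked} if they alternate.

\begin{lem}\label{lem:G}
\begin{enumerate}
\item Every geodesic segment in $\Sigma_G$ extends to a ray. The boundary $\partial\Sigma_G$ is a circle, the ends of seams are dense in it, and distinct seams have no end in common.
\item Through each vertex $v$ of a seam $L$ there passes exactly one other seam $L(v)$. The map $v\mapsto L(v)$ is a bijection from the vertices of $L$ to the seams whose ends are linked with those of $L$.
\item There is a constant $C$ such that every ray from a point of $L$ to an end of $L(v)$ passes within distance $C$ of $v$.
\end{enumerate}
\end{lem}
\begin{proof}
Segments extend because $\Sigma_G$ has no free face.
Sending each vertex to the center of the corresponding hexagon gives an equivariant quasi-isometry $\Sigma_G\to\mathbb H^2$, which identifies the boundaries.
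A seam corresponds to a geodesic of $\mathbb H^2$ that crosses each hexagon it meets along the diameter joining the midpoints of two opposite sides.
These geodesics are axes of elements of a cocompact discrete group, and they form an invariant family.
This gives claim 1.

Two of these geodesics have linked ends exactly when they cross, and they can cross only once, at the center of a hexagon.
Exactly two of them pass through each center.
This gives claim 2.

Finally, a half of $L$ and a half of $L(v)$ issuing from $v$ form a quasi-geodesic with uniform constants, since the corresponding rays in $\mathbb H^2$ meet at an angle of at least $\pi/3$.
Claim 3 follows from the stability of quasi-geodesics in the Gromov hyperbolic space $\Sigma_G$.
\end{proof}

\subsection{The group $W$ and its Davis complex}

Let $(H,R,\lambda)$ be admissible.
Take six copies $(H_i,R_i)$ of $(H,R)$, for $1\le i\le 6$, and let $a_i,b_i\in R_i$ be the copies of $a,b$.
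Put
\[
S=R_1\sqcup\dots\sqcup R_6\sqcup\{e_1,e_1',e_2,e_2'\}.
\]
Keep the given relations in each $R_i$.
Let $R_1$ commute with $R_2$, let $R_3$ commute with $R_4$, and let $R_5$ commute with $R_6$.
Let cyclically consecutive terms commute in each of the two sequences
\[
(a_2,a_3,e_1,b_2,b_3,e_1')\qquad\text{and}\qquad(a_4,a_5,e_2,b_4,b_5,e_2').
\]
All remaining labels are $\infty$.
This defines a Coxeter system $(W,S)$ of rank $6|R|+4$.
We give $R_i$ the weight $\lambda$ and the four new generators the weight $1$, and we denote the Davis complex by $X=X(H,R,\lambda)$.

The two sequences generate copies $G_1,G_2$ of $G$.
With $D_i=\langle a_i,b_i\rangle$, the presentation shows that
\begin{equation}\label{eq:amalgam}
W=(H_1\times H_2)*_{D_2}G_1*_{D_3}(H_3\times H_4)*_{D_4}G_2*_{D_5}(H_5\times H_6).
\end{equation}
By Proposition \ref{prop:centralizer}(1), the centralizers of $D_2,D_3,D_4,D_5$ are $H_1,H_4,H_3,H_6$, respectively.

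\begin{rem}\label{rem:samegroup}
The amalgam (\ref{eq:amalgam}) depends only on the group $H$ and its elements $a,b$.
Hence two admissible generating sets of $H$ with the same $a$ and $b$ give two Coxeter generating sets of one group $W$.
\end{rem}

The translates of the Davis complexes of the five vertex groups in (\ref{eq:amalgam}) are called \emph{pieces}.
A piece is either a \emph{sheet}, which is a copy of $\Sigma_G$, or a \emph{block}, which is a copy of $\Sigma_H\times\Sigma_H$.
The blocks coming from $H_3\times H_4$ are the \emph{middle blocks}.
The translates of the lines of $D_2,\dots,D_5$ are the \emph{seams} of $X$.
Pieces and seams are closed and convex, and they are the vertices and the edges of the Bass--Serre tree $\mathcal T$ of (\ref{eq:amalgam}).
Each edge of $\mathcal T$ joins a block to a sheet.

The \emph{seams of a piece} are the edges of $\mathcal T$ at that piece.
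For a sheet these are the seams of Lemma \ref{lem:G}.
For a block, after exchanging the factors if necessary, they are the lines $\{u\}\times h\ell$ with $u,h\in H$; a middle block has the seams $h\ell\times\{u\}$ as well.

A seam $L$ cuts $\mathcal T$ into two subtrees.
Let $X_L^+$ be the union of the pieces in the subtree containing the sheet of $L$, and $X_L^-$ the union of the pieces in the other subtree.

\begin{lem}\label{lem:cut}
The subcomplexes $X_L^\pm$ are convex, and
\[
\partial X=\partial X_L^+\cup\partial X_L^-,\qquad \partial X_L^+\cap\partial X_L^-=\partial L .
\]
\end{lem}
\begin{proof}
The five pieces through a vertex $w$ form a path in $\mathcal T$.
A cell $wW_I$ lies in those of them whose generating sets contain $I$.
These form a nonempty subpath, and the cell lies in every seam of this subpath.
Hence $X=X_L^+\cup X_L^-$ and $X_L^+\cap X_L^-=L$, so Lemma \ref{lem:sides} applies.
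\end{proof}

\section{The decomposition of $\partial X$}\label{sec:decomp}

Put $Z=\partial X$.
We define certain subsets of $Z$ geometrically, and then show that they are determined by the topology.

\subsection{Pole pairs}

The two-point set $\partial L$, for a seam $L$, is called a \emph{pole pair}.

\begin{lem}\label{lem:poles}
\begin{enumerate}
\item Two pole pairs are equal or disjoint. Two distinct seams have the same ends if and only if they are parallel seams of one block.
\item A pole pair that meets the boundary of a piece is the boundary of a seam of that piece.
\item The intersection of the boundaries of two distinct pieces is contained in a pole pair.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that distinct seams $L,L'$ have a common end $z$, and consider the path in $\mathcal T$ whose first and last edges are $L$ and $L'$.
By Lemma \ref{lem:cut}, $z$ is an end of every seam on this path.
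By Lemma \ref{lem:G}(1), no interior vertex of the path is a sheet.
So $L$ and $L'$ are seams of one block.
They are parallel by (B3) and Lemma \ref{lem:H}(1).
This proves claim 1.

Let $L$ be a seam and $Y$ a piece of which it is not a seam.
Let $L_1$ be the first edge of the path from $Y$ to $L$.
Then $\partial L\cap\partial Y\subseteq\partial L_1$ by Lemma \ref{lem:cut}, and claim 2 follows from claim 1.
Claim 3 is Lemma \ref{lem:cut} for a seam between the two pieces.
\end{proof}

Thus a pole pair $p$ determines a block $B$.
\emph{Coordinates for $p$} are an identification $B=\Sigma_H\times\Sigma_H$, obtained by translating by an element of $W$ and possibly exchanging the factors, in which the seams with boundary $p$ are
\[
L_u=\{u\}\times\ell\qquad(u\in H).
\]
These seams are the translates of $L_1$ by the centralizer of its dihedral group.
Independently of the coordinates, we put
\[
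\Pi(p)=\partial(\Sigma_H\times\ell)=\partial\Sigma_H*p .
\]

\begin{lem}\label{lem:dense}
The union $Z_0$ of the boundaries of the pieces is dense in $Z$.
Hence $Z$ is connected.
\end{lem}
\begin{proof}
Let $z\in Z$, and choose vertices $x_n\to z$.
A nontrivial final portion of the geodesic from the base point to $x_n$ lies in a cell, hence in a piece $Y$.
It extends to a ray in $Y$, by Lemma \ref{lem:G}(1) or by Lemma \ref{lem:H}(2) applied to both factors.
We obtain a ray from the base point through $x_n$ with end $z_n\in\partial Y$, and $z_n\to z$ by (B2).
The set $Z_0$ is connected, because the boundary of every piece is connected and the boundaries of adjacent pieces meet.
\end{proof}

\subsection{Leaves}

For a seam $L$, put
\[
U_L=\partial X_L^+\smallsetminus\partial L=Z\smallsetminus\partial X_L^- .
\]
The \emph{leaves} of a pole pair $p$ are the sets $U_L$ with $\partial L=p$.
In coordinates for $p$ we write $U_u$ for $U_{L_u}$.

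\begin{prop}\label{prop:components}
\begin{enumerate}
\item Let $p$ be a pole pair. Its leaves are open in $Z$, and they are distinct connected components of $Z\smallsetminus p$. There is exactly one further component, and it contains $\Pi(p)\smallsetminus p$.
\item If a two-point set $\{x,y\}\subseteq Z$ is not a pole pair, then its complement has at most two components.
\end{enumerate}
\end{prop}
\begin{proof}
Let $L$ be a seam with $\partial L=p$, and let $Y$ be its sheet.
By Lemma \ref{lem:cut} and (B1), the set $U_L$ is open in $Z$ and closed in $Z\smallsetminus p$.
We show that it is connected.

For each seam $L'\ne L$ of $Y$, let $E(L')$ be the union of the boundaries of the pieces that are separated from $Y$ by $L'$ in $\mathcal T$.
This set is connected and meets $\partial Y$ exactly in $\partial L'$, so it misses $p$.
The set $U_L\cap Z_0$ is the union of the sets $E(L')$ and the two open arcs of $\partial Y\smallsetminus p$.
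Each $E(L')$ meets one of the arcs, and by Lemma \ref{lem:G}(2) some $E(L')$ meets both.
So $U_L\cap Z_0$ is connected.
It is dense in the open set $U_L$, which is therefore connected.
It follows that $U_L$ is a component of $Z\smallsetminus p$, and also that $\partial X_L^+=\overline{U_L}$ is connected.
Distinct seams $L_u,L_v$ give disjoint leaves, since $X_{L_u}^+\subseteq X_{L_v}^-$.

Let $B$ be the block of $p$.
A ray starting in $B$ either stays in $B$, or enters $X_{L'}^+\smallsetminus L'$ for some seam $L'$ of $B$.
In the second case it never returns to the convex set $X_{L'}^-$.
Hence the complement of the leaves in $Z\smallsetminus p$ is
\[
(\partial B\smallsetminus p)\ \cup\ \bigcup_{L'}\partial X_{L'}^+ ,
\]
where $L'$ runs over the seams of $B$ with $\partial L'\neq p$.
The set $\partial B\smallsetminus p$ is connected by Lemmas \ref{lem:join} and \ref{lem:H}(2), and every connected set $\partial X_{L'}^+$ meets it.
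This proves claim 1.

Now suppose that $\{x,y\}$ is not a pole pair.
For a piece $Y$, the set $\partial Y\smallsetminus\{x,y\}$ is connected unless $Y$ is a sheet whose boundary contains both points, in which case it has two components.
By Lemma \ref{lem:poles}(3) there is at most one such sheet.
Moreover, the boundaries of two adjacent pieces share a point other than $x$ and $y$.
So $Z_0\smallsetminus\{x,y\}$ has at most two components.
It is dense in $Z\smallsetminus\{x,y\}$, and claim 2 follows.
\end{proof}

\subsection{Markers}

Let $L$ be a seam with sheet $Y$.
The \emph{markers} of the leaf $U_L$ are the ends of those seams of $Y$ whose ends are linked with $\partial L$ in the circle $\partial Y$.
Fix coordinates for $p=\partial L$, and let $L=L_u$.
By Lemma \ref{lem:G}(2), each marker of $U_u$ is an end of the seam crossing $L_u$ at a unique vertex $(u,\ell(k))$.
We call $k$ its \emph{height}.
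\emph{Every leaf has exactly two markers of each height $k\in\mathbb Z$.}

As in (B3), we write the points of $\Pi(p)\smallsetminus p$ as pairs $(\xi,\sigma)\in\partial\Sigma_H\times\mathbb R$.

\begin{lem}\label{lem:convergence}
Let $u_n\in H$ with $|u_n|\to\infty$, and let $m_n$ be a marker of $U_{u_n}$ of height $k_n$.
Then every accumulation point of $(m_n)$ lies in $\Pi(p)$.
Moreover, $m_n\to(\xi,\sigma)$ if and only if $u_n\to\xi$ and $k_n/|u_n|\to\sigma$.
\end{lem}
\begin{proof}
Take the base point $o=(1,1)$ of the block.
The ray from $o$ to $m_n$ starts in $X_{L_{u_n}}^-$ and leaves this set, so it meets $L_{u_n}$.
From that point on it lies in the sheet of $L_{u_n}$, by (B1).
By Lemma \ref{lem:G}(3) it passes within distance $C$ of the vertex $(u_n,\ell(k_n))$.
These vertices lie in $\Sigma_H\times\ell$ and tend to infinity, so both statements follow from (B2) and (B3).
\end{proof}

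\begin{cor}\label{cor:limits}
The set $\Pi(p)\smallsetminus p$ consists of the points of $Z\smallsetminus p$ that are limits of markers taken from pairwise distinct leaves of $p$.
The leaves of $p$ are exactly the components of $Z\smallsetminus p$ that are open in $Z$.
\end{cor}
\begin{proof}
Given $(\xi,\sigma)$, choose distinct vertices $u_n\to\xi$ and take $k_n=\lfloor\sigma|u_n|\rfloor$.
Lemma \ref{lem:convergence} then gives the first statement.
In particular, the component containing $\Pi(p)\smallsetminus p$ is not open, and the second statement follows from Proposition \ref{prop:components}(1).
\end{proof}

\subsection{Topological invariance}

Let $p$ be a pole pair and $U$ one of its leaves.
We say that a pole pair $r\subseteq U$ is \emph{visible} from $p$ if, for every pole pair $r'$ other than $p$ and $r$, the set $p\cup r$ lies in a single component of $Z\smallsetminus r'$.

\begin{lem}\label{lem:visible}
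Let $L$ be a seam with sheet $Y$.
The pole pairs in $U_L$ that are visible from $p=\partial L$ are exactly the boundaries of the seams of $Y$ other than $L$.
The closure of their union is $\partial Y$.
\end{lem}
\begin{proof}
Let $r'$ be any pole pair.
If $r'$ misses the circle $\partial Y$, then this circle lies in one component of $Z\smallsetminus r'$.
Otherwise $r'=\partial L'$ for a seam $L'$ of $Y$, by Lemma \ref{lem:poles}(2), and $\partial Y\smallsetminus r'$ lies in the component $U_{L'}$.
Hence the boundary of every seam of $Y$ other than $L$ is visible from $p$.

Conversely, let $r=\partial L''\subseteq U_L$, and suppose that $r$ is not the boundary of a seam of $Y$.
Let $L'$ be the first edge of the path in $\mathcal T$ from $Y$ to $L''$.
Then $r\subseteq\partial X_{L'}^-$, so $r$ misses $U_{L'}$.
In particular $L'\ne L$, whence $p\subseteq U_{L'}$.
As $U_{L'}$ is a component of $Z\smallsetminus\partial L'$, the pair $r$ is not visible from $p$.
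The last statement follows from Lemma \ref{lem:G}(1).
\end{proof}

From now on, $X'=X(H',R',\lambda')$ is a second space of the same kind, and the objects attached to it carry a prime.

\begin{thm}\label{thm:invariance}
Let $f:\partial X\to\partial X'$ be a homeomorphism, and let $p$ be a pole pair of $X$.
\begin{enumerate}
\item The set $f(p)$ is a pole pair, and $f$ induces a bijection from the leaves of $p$ to the leaves of $f(p)$.
\item For each leaf $U$, the map $f$ sends the markers of $U$ bijectively onto the markers of $f(U)$.
\item We have $f(\Pi(p))=\Pi(f(p))$.
\end{enumerate}
\end{thm}
\begin{proof}
By Proposition \ref{prop:components}, the pole pairs are the two-point sets whose complements have infinitely many components.
Together with Corollary \ref{cor:limits}, this proves claim 1.
Consequently $f$ preserves visibility.
By Lemma \ref{lem:visible}, it maps the boundary circle of the sheet belonging to $U$ onto that of the sheet belonging to $f(U)$, and it matches the boundaries of their seams.
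A homeomorphism of circles preserves linking, so claim 2 holds.
Claim 3 now follows from Corollary \ref{cor:limits}.
\end{proof}

\section{Determination of the growth exponent}\label{sec:exponent}

Let $f:\partial X\to\partial X'$ be a homeomorphism, and put $\delta=\delta(H)$ and $\delta'=\delta(H')$.

Fix a middle block $B=\Sigma_H\times\Sigma_H$ of $X$ and its two pole pairs
\[
p=\partial(\{1\}\times\ell),\qquad q=\partial(\ell\times\{1\}),
\]
with positive ends $p^+$ and $q^+$.
The intersection $\Pi(p)\cap\Pi(q)$ is the circle $q*p=\partial(\ell\times\ell)$.
Its open arc from $q^+$ to $p^+$ consists of the points
\[
z(\sigma)=(\ell^+,\sigma)\qquad(0<\sigma<\infty),
\]
where $z(\sigma)$ is the end of the ray $t\mapsto(\ell(t),\ell(\sigma t))$.

Put $p'=f(p)$ and $q'=f(q)$, and choose coordinates for $p'$ on its block $B'$.
Since $q\subseteq\Pi(p)$, Theorem \ref{thm:invariance} gives $q'\subseteq\Pi(p')\smallsetminus p'$.
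By Lemma \ref{lem:poles}(2), $q'$ is the boundary of a seam of $B'$.
It lies in the boundary of the first factor, because $\Pi(p')$ meets that of the second factor only in $p'$.
So $B'$ is a middle block.
Acting by $H'\times H'$, we may arrange that
\[
p'=\partial(\{1\}\times\ell'),\qquad q'=\partial(\ell'\times\{1\}),
\]
and that $f(p^+)$ and $f(q^+)$ are the positive ends.
By Theorem \ref{thm:invariance}(3), $f$ maps the circle $q*p$ onto $q'*p'$.
Hence there is an increasing homeomorphism $\varphi$ of $(0,\infty)$ with
\[
f(z(\sigma))=z'(\varphi(\sigma)).
\]

\begin{prop}\label{prop:lipschitz}
For $0<\sigma_1<\sigma_2$ we have
\[
\varphi(\sigma_2)-\varphi(\sigma_1)\le\frac{\delta'}{\delta}\,(\sigma_2-\sigma_1).
\]
\end{prop}
\begin{proof}
Theorem \ref{thm:invariance}(1) gives a bijection $H\to H'$, $u\mapsto u'$, such that $f$ maps the leaf $U_u$ of $p$ onto the leaf $U'_{u'}$ of $p'$.
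Put
\[
\mu=\frac{\sigma_2-\sigma_1}{\varphi(\sigma_2)-\varphi(\sigma_1)}.
\]
We first show that
\begin{equation}\label{eq:ratio}
\limsup_{n\to\infty}\frac{|u_n'|}{|u_n|}\le\mu\qquad\text{for every sequence $u_n\to\ell^+$ in $H$.}
\end{equation}

Since balls contain finitely many vertices, we have $|u_n'|\to\infty$.
Choose a marker of $U_{u_n}$ of height $\lfloor|u_n|\rfloor$.
By Lemma \ref{lem:convergence} these markers converge to $z(1)$.
Their images are markers of the leaves $U'_{u_n'}$ and converge to $z'(\varphi(1))$.
The same lemma now shows that $u_n'\to\ell'^+$.

Fix $\varepsilon>0$, and consider the intervals
\[
J_n=\bigl[(\sigma_1-\varepsilon)|u_n|,\ (\sigma_2+\varepsilon)|u_n|\bigr],\qquad
J_n'=\bigl[\varphi(\sigma_1)|u_n'|,\ \varphi(\sigma_2)|u_n'|\bigr].
\]
We claim that, for large $n$, every marker of $U'_{u_n'}$ with height in $J_n'$ is the image of a marker of $U_{u_n}$ with height in $J_n$.
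If not, then along a subsequence there are markers $m_n'$ of height $k_n'\in J_n'$ whose preimages have height $k_n\notin J_n$.
After passing to a further subsequence, $k_n'/|u_n'|$ converges to $\varphi(\sigma)$ for some $\sigma\in[\sigma_1,\sigma_2]$.
Then $m_n'\to z'(\varphi(\sigma))$, so $f^{-1}(m_n')\to z(\sigma)$.
Lemma \ref{lem:convergence} gives $k_n/|u_n|\to\sigma$, which contradicts $k_n\notin J_n$.

Both leaves have exactly two markers of each height.
Hence, for large $n$, the interval $J_n'$ contains no more integers than $J_n$, and
\[
\bigl(\varphi(\sigma_2)-\varphi(\sigma_1)\bigr)|u_n'|-1\le(\sigma_2-\sigma_1+2\varepsilon)|u_n|+1 .
\]
As $\varepsilon$ was arbitrary, this proves (\ref{eq:ratio}).

Let $\eta>0$.
Since $\overline{\Sigma_H}$ is metrizable, (\ref{eq:ratio}) provides a neighborhood $V$ of $\ell^+$ such that $|u'|\le(\mu+\eta)|u|$ for all $u\in V\cap H$.
The map $u\mapsto u'$ is injective, so
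\[
\#\{u\in V\cap H\mid |u|\le\rho\}\ \le\ \#\{h\in H'\mid |h|\le(\mu+\eta)\rho\}
\]
for all $\rho$.
By Lemma \ref{lem:H}(3) we obtain $\delta\le(\mu+\eta)\delta'$.
Letting $\eta\to0$ gives $1/\mu\le\delta'/\delta$, as required.
\end{proof}

We now compare the information coming from $p$ with that coming from $q$.

\begin{thm}\label{thm:main}
Let $(H,R,\lambda)$ and $(H',R',\lambda')$ be admissible.
If $\partial X(H,R,\lambda)$ and $\partial X(H',R',\lambda')$ are homeomorphic, then $\delta(H)=\delta(H')$.
\end{thm}
\begin{proof}
Keep the notation above.
Taking $\sigma_2=1$ and letting $\sigma_1\to0$ in Proposition \ref{prop:lipschitz}, we obtain $\varphi(1)\le\delta'/\delta$.
Now exchange the two factors in both $B$ and $B'$.
This exchanges $p$ with $q$ and $p'$ with $q'$, and it replaces each slope by its reciprocal.
The function $\varphi$ is therefore replaced by $\sigma\mapsto1/\varphi(1/\sigma)$, and the same inequality becomes $1/\varphi(1)\le\delta'/\delta$.
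Multiplying the two inequalities gives $\delta\le\delta'$.
The argument applied to $f^{-1}$ gives $\delta'\le\delta$.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Growth of free products}

Let $(K,T)$ be a weighted Coxeter system, and let $N\ge2$.
Let $K^{(N)}$ be obtained by adding $N$ free generators $c_1,\dots,c_N$ of weight $1$.
We always take $a=c_1$ and $b=c_2$.
For $N\ge3$ this system is admissible.

\begin{lem}\label{lem:freeproduct}
Suppose that $\delta=\delta(K^{(N)})$ is positive.
Then $\delta\ge\log(N-1)$.
If moreover $P_K(s)<\infty$ for some $s<\delta$, then
\[
N\,P_K(\delta)=1+e^{\delta}.
\]
\end{lem}
\begin{proof}
Every element of $K^{(N)}$ has a unique expression $k_0c_{i_1}k_1\cdots c_{i_j}k_j$ with $j\ge0$ and $k_l\in K$, in which $k_l\neq1$ whenever $0<l<j$ and $i_l=i_{l+1}$.
The edges labelled $c_i$ separate, so its distance from $1$ is $j+\sum_l|k_l|$.
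Hence
\[
P_{K^{(N)}}(s)=P_K(s)+N P_K(s)^2\sum_{j\ge1}e^{-js}\bigl(NP_K(s)-1\bigr)^{j-1}.
\]
This is finite if and only if $NP_K(s)<1+e^s$.
The first statement follows from $P_K\ge1$.
The second follows because $P_K$ is continuous to the right of any point where it is finite.
\end{proof}

\subsection{Generating sets of different ranks}

\begin{thm}\label{thm:dihedral}
There is a group $W$ with Coxeter generating sets $S$ and $S'$, of ranks $34$ and $40$, such that $\partial\Sigma(W,S)$ and $\partial\Sigma(W,S')$ are not homeomorphic.
\end{thm}
\begin{proof}
Let $K$ be the dihedral group of order $12$.
It has the Coxeter generating set $T=\{x,y\}$ with $m_{x,y}=6$, and also the Coxeter generating set $T'=\{x,\,yxy,\,(xy)^3\}$ of type $A_2\times A_1$.
With weight $1$, the Davis complex for $T$ is a regular $12$-gon with unit sides.
The distances from one vertex to the others are $1$ twice, $2\cos(\pi/12)>\sqrt2$ twice, and seven values that are at least $1+\sqrt3>\sqrt5$.
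The Davis complex for $T'$ is a hexagonal prism with unit edges, and the distances are
\[
1,\ 1,\ 1,\ \sqrt2,\ \sqrt2,\ \sqrt3,\ \sqrt3,\ 2,\ 2,\ 2,\ \sqrt5 .
\]
Comparing the two lists term by term, we see that the series $P_K(s)$ for $T$ is strictly smaller than that for $T'$, for every $s>0$.
By Lemma \ref{lem:freeproduct}, the two resulting generating sets of $H=K^{(3)}$ have different growth exponents.
They have ranks $5$ and $6$, so Remark \ref{rem:samegroup} and Theorem \ref{thm:main} give the result.
\end{proof}

\subsection{Twist-equivalent generating sets}

Fix $m\geq2$.
For $0\le r\le m$, consider the Coxeter system on $\{x,y,t_1,\dots,t_m\}$ in which $m_{x,y}=3$, the generator $t_i$ commutes with $x$ for $i\le r$ and with $y$ for $i>r$, and all other labels are $\infty$.
The element $w_0=xyx$ conjugates $x$ to $y$.
So replacing one $t_i$ by $w_0t_iw_0$ is a twist along $J=\{x,y\}$ which changes the generator that $t_i$ commutes with.
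These systems are therefore realized by twist-equivalent generating sets $T_0,\dots,T_m$ of a single group $K$.
All weights are $1$ in this subsection.

For $T_r$, the graph $\mathcal C$ of Proposition \ref{prop:centralizer}(2) is one edge joining $x$ to $y$, with $r$ loops at $x$ and $m-r$ loops at $y$.
A twist slides a loop along this edge.
The structure of $Z_K(x)$ depends only on the total number of loops.
The next lemma shows that the metric also records where they are attached.

\begin{lem}\label{lem:loops}
The number of vertices of $\Sigma(K,T_r)$ at distance $\sqrt5$ from $1$ is the number of ordered pairs of distinct loops at a common vertex of $\mathcal C$, namely
\[
r(r-1)+(m-r)(m-r-1).
\]
\end{lem}
\begin{proof}
The $2$-cells are regular hexagons and squares with unit sides, and there are no cells of higher dimension.
An edge labelled $t_i$ lies in only one $2$-cell, and no edge lies in two hexagons.

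Consider a geodesic between two vertices that has no vertex in its interior.
If it lies in one cell, then its length is $1$, $\sqrt2$, $\sqrt3$ or $2$.
Otherwise it passes through $2$-cells $C_0,\dots,C_k$ with $k\ge1$, crossing interiors of edges labelled $x$ or $y$, and it is straight when these cells are unfolded in the plane.
Its portion in $C_0$ joins a vertex to a side not containing that vertex, so has length at least $1$.
The same holds in $C_k$.
Its portion in any square joins the two opposite sides labelled $x$ or $y$.
Such a portion has length at least $1$ and makes an angle of at most $\pi/4$ with the normal to these sides.

Let $k=1$.
If both cells are squares, the geodesic is a diagonal of a $2\times1$ rectangle and has length $\sqrt5$.
If one is a hexagon, place the common edge from $(0,0)$ to $(0,1)$ and the end lying in the square at $(-1,0)$.
The other end has positive second coordinate, so it is $(\sqrt3/2,3/2)$ or $(\sqrt3,1)$.
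The squared length is $4+\sqrt3$ or $5+2\sqrt3$, and both exceed $5$.

Let $k\ge2$.
If $C_1$ is a square, the length is at least $3$.
If $C_1$ is a hexagon, then $C_0$ and $C_2$ are squares.
The inward normal of one side of a hexagon makes the angle $2\pi/3>\pi/4+\pi/4$ with the outward normal of an adjacent side.
So the geodesic crosses two non-adjacent sides of $C_1$, and its length is again at least $3$.

In particular, each geodesic considered so far has length $1$ or at least $\sqrt2$.
A geodesic between vertices with a further vertex in its interior therefore has length $2$ or at least $1+\sqrt2>\sqrt5$.

Thus the length $\sqrt5$ occurs exactly for the diagonals across two squares with a common edge; these diagonals are local geodesics, hence geodesics.
Such a diagonal starting at $1$ is determined by an ordered pair of distinct generators $t_i,t_j$ commuting with the same element of $\{x,y\}$.
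Different pairs give different end points, by uniqueness of geodesics.
\end{proof}

\begin{thm}\label{thm:twist}
For every $k\ge2$ there is a one-ended Coxeter group $W$ with twist-equivalent finite Coxeter generating sets $S_1,\dots,S_k$ such that the boundaries $\partial\Sigma(W,S_i)$ are pairwise non-homeomorphic.
\end{thm}
\begin{proof}
Take $m=2k$, and let $P_r$ be the series $P_K$ for $T_r$, where $1\le r\le k$.
The numbers in Lemma \ref{lem:loops} are distinct for these values of $r$.
Hence, for $r\ne r'$, there is a least distance $d$ that occurs with different multiplicities in $P_r$ and $P_{r'}$, and $e^{ds}(P_r(s)-P_{r'}(s))$ tends to a nonzero integer as $s\to\infty$.
So there is $s_0>0$ such that $P_1(s),\dots,P_k(s)$ are finite and pairwise distinct for all $s\ge s_0$.

Choose $N\ge3$ with $\log(N-1)>s_0$, and put $H=K^{(N)}$.
Let $\delta_r$ be its growth exponent for the generating set $T_r\cup\{c_1,\dots,c_N\}$.
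By Lemma \ref{lem:freeproduct} we have $\delta_r>s_0$ and $NP_r(\delta_r)=1+e^{\delta_r}$.
The $\delta_r$ are therefore pairwise distinct.
By Remark \ref{rem:samegroup} and Theorem \ref{thm:main}, we obtain Coxeter generating sets $S_1,\dots,S_k$ of one group $W$ with pairwise non-homeomorphic boundaries.

It remains to check that they are twist-equivalent in $W$.
Let $J$ be the copy of $\{x,y\}$ in one of the six factors $H_i$.
Then $J^\perp$ is the generating set of the factor that commutes with $H_i$.
The copy of any $t_j$ in $H_i$ has label $\infty$ with every other generator outside $J\cup J^\perp$.
Conjugating it by the longest element of $W_J$ is thus a twist of the whole generating set.
Finally, $W$ is one-ended because its boundary is nonempty and connected, by Lemma \ref{lem:dense}.
\end{proof}

\subsection{A right-angled Coxeter group}

\begin{thm}\label{thm:rightangled}
There is a right-angled Coxeter group of rank $22$ that acts properly and cocompactly on two-dimensional CAT(0) complexes $X_t$, $t>0$, whose boundaries are pairwise non-homeomorphic.
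\end{thm}
\begin{proof}
Let $H=\langle a\rangle*\langle b\rangle*\langle c\rangle$ with $\lambda(c)=t$, and let $X_t$ be the corresponding space.
The group $W$ is right-angled of rank $22$ and does not depend on $t$.
The blocks are products of two trees, so $X_t$ has dimension two.
Lemma \ref{lem:freeproduct}, with $K=\langle c\rangle$ and $N=2$, gives
\[
e^{\delta}=1+2e^{-t\delta}.
\]
Since $\delta>0$, this equation determines $t$ from $\delta$, and Theorem \ref{thm:main} applies.
\end{proof}

For integers $t$, subdividing the rectangles of $X_t$ gives CAT(0) square complexes.
So this group also has infinitely many cocompact cubulations with pairwise non-homeomorphic visual boundaries.

\begin{rem}
In all three theorems the group $H$ is virtually free.
By (\ref{eq:amalgam}), the group $W$ then has virtual cohomological dimension two.
The dimension of a boundary is one less than the virtual cohomological dimension \cite{Bes}, so all these boundaries are one-dimensional.
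This cannot be lowered: a Coxeter group with zero-dimensional boundary is virtually free, hence word hyperbolic, and its boundary is unique.
\end{rem}

\end{document}
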